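\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Coord}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Rcap}{\mathsf{R}}
\newcommand{\firsteigen}{\mathcal{E}_{\sigma_1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

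\begin{document}

\title[Steklov eigenspaces under gluing]{On Steklov Eigenspaces for Stackings and Desingularizations of Free Boundary Minimal Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first Steklov eigenspace of an embedded free boundary minimal surface in $\B^3$ is conjectured to be the span of the coordinate functions. We prove that this property survives gluing, with no hypothesis of symmetry. If it holds for a nonflat surface $M$, then it holds for every embedded free boundary minimal surface close as a varifold to an integer multiple of $M$, or to the union of such a multiple with distinct equatorial disks. Nothing is assumed about the genus of the nearby surface or the way its sheets are joined. In particular, the conjecture holds for doublings of the critical catenoid and for desingularizations of the catenoid and a disk. We also show that Yau's first eigenvalue conjecture, in its eigenspace form, passes from a surface of genus at least two in $\Sph^3$ to all of its stackings.
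\end{abstract}
\maketitle

\section{Introduction}

Many of the known free boundary minimal surfaces in the unit ball $\B^3$ are obtained from simpler ones by gluing. One either \emph{stacks} several nearby copies of a surface and joins them by necks \cite{LDG}, or \emph{desingularizes} surfaces that cross \cite{KapLi}. On any free boundary minimal surface $\Sigma$, the span $\Coord(\Sigma)$ of the coordinate functions consists of Steklov eigenfunctions with eigenvalue $1$. The central question is how it compares with the first eigenspace $\firsteigen(\Sigma)$.

\begin{conjecture}[Fraser-Li \cite{FraserLi}, Kusner-McGrath \cite{KM}]
\label{CFL}
Every embedded free boundary minimal surface $\Sigma\subset\B^3$ has $\sigma_1(\Sigma)=1$, and moreover $\firsteigen(\Sigma)=\Coord(\Sigma)$.
\end{conjecture}

Fraser-Li proved $\sigma_1\geq\frac12$. Parise-Zhu \cite{PZ} recently established the conjecture for annuli, and Chodosh-Gianocca \cite{CG} for genus zero. In positive genus, the verifications known to us, such as \cite[Theorem 5.2]{KM}, need a symmetry group with a simple fundamental domain. Our main result needs no symmetry and allows any genus.

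\begin{theorem}
\label{Tmain}
Let $M\subset\B^3$ be a nonflat embedded free boundary minimal surface with $\firsteigen(M)=\Coord(M)$. Let $m\geq1$ be an integer, and let $D_1,\dots,D_l$, $l\geq0$, be distinct equatorial disks. If embedded free boundary minimal surfaces $\Sigma_j$ converge as varifolds to
\[
mM+D_1+\dots+D_l,
\]
then $\firsteigen(\Sigma_j)=\Coord(\Sigma_j)$ for all large $j$. The same holds for $m=0$ if $l\geq3$ and the disks have no common diameter.
\end{theorem}

The model for Conjecture \ref{CFL} is the corresponding statement for the Laplacian on closed surfaces.

\begin{conjecture}[Yau \cite{Yau}; see {\cite[Conjecture 4]{KM}}]
\label{CYau}
Every closed embedded minimal surface $\Sigma\subset\Sph^3$ has $\lambda_1(\Sigma)=2$, and moreover $\Ecal_{\lambda_1}(\Sigma)=\Coord(\Sigma)$.
\end{conjecture}

Choi-Wang \cite{ChoiWang} proved $\lambda_1\geq1$. The equality $\lambda_1=2$ is known for several symmetric families \cite{ChoeSoret,KM,Pigazzini}; see \cite[Remark 1.8]{Zhao} for a recent list. Chen \cite{Chen} proved the analogous statement in all dimensions for hypersurfaces of constant scalar curvature.

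\begin{theorem}
\label{Tsphere}
Let $M\subset\Sph^3$ be a closed embedded minimal surface of genus at least two with $\Ecal_{\lambda_1}(M)=\Coord(M)$. If closed embedded minimal surfaces $\Sigma_j$ converge as varifolds to $mM$ for some integer $m\geq1$, then $\Ecal_{\lambda_1}(\Sigma_j)=\Coord(\Sigma_j)$ for all large $j$.
\end{theorem}

We do not prove either conjecture in full. Section \ref{Sapp} describes the limits that our method leaves out.

\subsection*{Brief discussion of the results}

Eigenvalues are in general only upper semicontinuous under varifold convergence. Sheets that are close in space may be poorly connected, and a function taking a different value on each sheet then has small energy but leaves no trace in the limit. Theorem \ref{Tlsc} excludes such hidden modes below the level $\frac12(1+\mu(M))$, where
\begin{equation}
\label{Emu}
\mu(M):=\inf_f\frac{\int_M\left(|\nabla f|^2+|A|^2f^2\right)}{\int_{\partial M}f^2}.
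\end{equation}
Theorem \ref{Tmu} shows that $\mu(M)>1$ for every nonflat embedded $M$, which is exactly what is needed. Among the surfaces covered are:
\begin{itemize}
\item the two families which \cite[Remark 6.2]{KM} singles out as beyond its nodal domain method, namely doublings of the critical catenoid \cite{LDG} and desingularizations of the catenoid and a disk \cite{KapLi};
\item all stackings, with any fixed number of sheets, of any nonflat surface of genus zero (using \cite{CG}).
\end{itemize}

\subsection*{Brief discussion of the methods}

As in \cite{ChoiWang,FraserLi}, we extend an eigenfunction harmonically off $\Sigma_j$ and apply Reilly's formula \cite{Reilly}. We use it with a weight, as in \cite{QiuXia}, and on both sides of the surface, as in \cite{Chen}. The extension of a hidden mode has a large gradient normal to $M$. Its Hessian should therefore detect the curvature of $M$, but nothing is known about the geometry of the necks.

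The new step is to subtract a divergence that extracts this curvature. The resulting error on $\Sigma_j$ cannot be estimated directly. It has the form of a small drift, however, and it vanishes identically if we use eigenfunctions of a slightly perturbed, non-self-adjoint operator.

The bound $\mu(M)>1$ comes from the two-point functions of Andrews \cite{Andrews}, Andrews-Langford-McCoy \cite{ALM} and Brendle \cite{BrendleLawson}, with the gradient term of \cite{BrendleRadius}. We add the curvatures of the largest tangent balls on the two sides of $M$. Finally, disks are handled by a Green's function whose image charges are all positive, in the spirit of the vector field in \cite{BrendleArea}.

\section{The Steklov Problem and Varifold Limits}
\label{Sprelim}

In the closed unit ball $\B^3$, with boundary $\Sph^2$, a \emph{surface} means a compact, connected, properly embedded free boundary minimal surface. We write $\nu$ for its unit normal and $A=-d\nu$ for its shape operator. The outward conormal is $\eta=x$, and it is a principal direction. Applying the divergence theorem to $|u|^2x$ gives
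\begin{equation}
\label{Etrace}
\int_{\partial\Sigma}|u|^2=2\int_\Sigma\left(|u|^2+\re\,\bar u\,\langle x,\nabla u\rangle\right).
\end{equation}

\begin{definition}
A \emph{configuration} is a nonzero varifold $V=mM+M_1+\dots+M_l$, where $M,M_1,\dots,M_l$ are distinct surfaces, called its \emph{sheets}, and $m\geq0$ is an integer. We omit $M$ if $m=0$. The space $H^1(V)$ consists of the collections of $H^1$ functions on the sheets whose traces agree along the curves where sheets meet.
\end{definition}

Let $Z$ be the set of points lying on at least two sheets. Distinct minimal surfaces are analytic and have isolated tangencies. So in the open ball $Z$ is a locally finite union of points and of arcs along which the sheets that meet are pairwise transverse.

Integrals over $V$ and $\partial V$ are counted with multiplicity. The Steklov eigenvalues $0=\sigma_0(V)\leq\sigma_1(V)\leq\cdots$ are the min-max values of $\int_V|\nabla u|^2/\int_{\partial V}u^2$ on $H^1(V)$. Put
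\[
Q_V(u,w):=\int_V\langle\nabla u,\nabla w\rangle-\int_{\partial V}uw,\qquad Q_V(u):=Q_V(u,u).
\]
Then $Q_V(1)<0$ and $\Coord\subset\ker Q_V$. If $V$ does not lie in a plane, the following are therefore equivalent: $\firsteigen=\Coord$; the form $Q_V$ has index one and kernel $\Coord$; and $\sigma_4(V)>1$.

\subsection*{Uniform estimates}

For the rest of this section, surfaces $\Sigma_j$ converge as varifolds to a configuration $V$. By the interior and boundary monotonicity formulas \cite{Allard,GJ}, $\Sigma_j\to\spt V$ in the Hausdorff sense, and the area of $\Sigma_j$ in any ball of radius $r$ is at most $Cr^2$. On $H^1(\Sigma_j)$ we use the norm
\[
\|u\|^2:=\int_{\Sigma_j}|\nabla u|^2+\int_{\partial\Sigma_j}|u|^2,
\]
which is uniformly equivalent to the usual one by \eqref{Etrace}.

\begin{lemma}
\label{Lunif}
The following hold with constants independent of $j$.
\begin{enumerate}[label=\emph{(\roman*)}]
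\item $\|u\|_{L^4(\Sigma_j)}\leq C\|u\|$.
\item If $\int|\nabla u|^2\leq R\int_{\partial\Sigma_j}|u|^2$, then $\|u\|\leq C_R\|u\|_{L^2(\Sigma_j)}$.
\item $\Sigma_j$ has at most $C_R$ Steklov eigenvalues in $[0,R]$.
\item If $U_j\rightharpoonup U$ weakly in $H^1(\B^3)$ and $\psi$ is smooth, then $\|U_j-\psi\|_{L^2(\Sigma_j)}\to\|U-\psi\|_{L^2(V)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply the Michael-Simon inequality \cite{MS}, with its boundary term, to $|u|^2$. Item (ii) follows from \eqref{Etrace}. By (i), the Neumann heat kernel of $\Sigma_j$ at time $1$ is uniformly bounded \cite[Section 2.4]{Davies}. Taking its trace bounds the number of Neumann eigenvalues below any fixed level, and (iii) follows from (ii).

For (iv), extend $U_j$ to $\R^3$ and let $U_j^\epsilon$ be its mollification at scale $\epsilon$. Then
\[
|U_j-U^\epsilon_j|^2(x)\leq C\Big(\int_{B_\epsilon(x)}\frac{|\nabla U_j|(y)}{|x-y|^{2}}\,dy\Big)^2\leq C\epsilon^{1/2}\int_{B_\epsilon(x)}\frac{|\nabla U_j|^2(y)}{|x-y|^{3/2}}\,dy.
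\]
The area bound gives $\|U_j-U_j^\epsilon\|^2_{L^2(\Sigma_j)}\leq C\epsilon$, and the same holds for $U$ on $V$. Since $U_j^\epsilon\to U^\epsilon$ uniformly, (iv) follows.
\end{proof}

The next lemma says that functions with bounded ambient extensions lose nothing in the limit.

\begin{lemma}
\label{Llimit}
Suppose that $U_j\rightharpoonup U$ in $H^1(\B^3)$ and that the traces $g_j=U_j|_{\Sigma_j}$ have $\|g_j\|\leq C$. Then $u=U|_V$ lies in $H^1(V)$, and
\[
\int_V|\nabla u|^2\leq\liminf_{j}\int_{\Sigma_j}|\nabla g_j|^2,\qquad\int_{\partial V}|u|^2=\lim_j\int_{\partial\Sigma_j}|g_j|^2.
\]
\end{lemma}

\begin{proof}
Along a subsequence, the vector measures $\nabla g_j\,d\mathcal H^2$ converge to $\mathbf w\,d\|V\|$, where $\int_V|\mathbf w|^2\leq\liminf\int|\nabla g_j|^2$. For a vector field $X$ supported in the open ball, $\int\langle\nabla g_j,X\rangle=-\int g_j\dv_{\Sigma_j}X$. Passing to the limit with Lemma \ref{Lunif}(iv) shows that $\mathbf w=\nabla u$ on each sheet away from $Z$.

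Consider two half-sheets leaving an arc of $Z$. Give each the coordinates $(s,t)$, where $s$ runs along the arc and $t$ is the distance from it, and let $u',u''$ be the two restrictions of $U$. Joining corresponding points by curves of length $O(t)$ around the arc gives, locally,
\[
\frac1\epsilon\int_\epsilon^{2\epsilon}\!\!\int|u'-u''|^2\,ds\,dt\leq C\int_{\operatorname{dist}(\cdot,Z)<C\epsilon}|\nabla U|^2\longrightarrow0.
\]
So all traces on the arc agree. Isolated points are removable for $H^1$, hence $u\in H^1(V)$. The last assertion follows from \eqref{Etrace}, because $g_j$ converges strongly and $\nabla g_j$ weakly.
\end{proof}

\section{A Reilly Identity with Drift}

Fix a smooth vector field $e$ and a smooth field $B$ of symmetric endomorphisms on $\B^3$. For a vector $F$, define
\[
\Theta(F):=\langle F,e\rangle BF-\langle BF,F\rangle e.
\]
Notice that $\Theta(F)\perp F$. On a surface $\Sigma$, define the tangent vector field
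\begin{equation}
\label{EY}
Y:=\langle B\nu,\nu\rangle e^\top-\langle e,\nu\rangle(B\nu)^\top.
\end{equation}
It does not depend on the sign of $\nu$, and it vanishes wherever $B\nu=0$.

The surface $\Sigma$ divides $\B^3$ into two sides. Call a continuous function $U$ on $\B^3$ \emph{admissible} if:
\begin{itemize}
\item on each side, $U$ is harmonic, lies in $W^{2,p}$ for all $p<\infty$, and is smooth up to the boundary away from $\partial\Sigma$;
\item $g:=U|_\Sigma$ is smooth, and the radial derivative $U_r$ is Lipschitz on $\Sph^2$.
\end{itemize}
Write $F=\nabla U$. Let $\rho$ be the sum of the outward normal derivatives of $U$ along $\Sigma$ from the two sides, and let $t$ be the tangential gradient of $U$ on $\Sph^2$. Integrals over $\B^3$ are taken over the two open sides.

\begin{prop}
\label{Preilly}
If $U$ is real and admissible and $\phi\in C^\infty(\B^3)$, then
\begin{multline}
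\label{Ereilly}
\int_{\B^3}\Big(\phi|\nabla^2U|^2-2\dv(\phi\,\Theta(F))+\nabla^2\phi(F,F)-|F|^2\Delta\phi\Big)\\
=-2\int_\Sigma\phi\,\rho\,\big(\Delta g+\langle Y,\nabla g\rangle\big)
+\int_{\Sph^2}\Big(2\phi\langle t,\nabla U_r\rangle-(\phi+\phi_r)|t|^2\Big)\\
+2\int_{\Sph^2}\Big(U_r\langle t,\nabla\phi\rangle-\phi U_r^2-\phi\langle\Theta(F),x\rangle\Big).
\end{multline}
\end{prop}

\begin{proof}
Since $U$ is harmonic, the field $X=\phi\,\nabla_FF+\langle F,\nabla\phi\rangle F-|F|^2\nabla\phi$ has divergence $\phi|\nabla^2U|^2+\nabla^2\phi(F,F)-|F|^2\Delta\phi$.

Consider a boundary face of one side, with outward normal $n$, second fundamental form $\mathrm{II}=dn$ and $H=\tr\mathrm{II}$. Write $F=\tau+an$ with $\tau$ tangent. Then
\[
\langle X,n\rangle=\phi\big(\langle\tau,\nabla a\rangle-\mathrm{II}(\tau,\tau)-a\dv\tau-Ha^2\big)+a\langle\tau,\nabla\phi\rangle-\phi_n|\tau|^2.
\]
On $\Sigma$ this equals
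\[
\dv(\phi a\tau)-2\phi a\Delta g-\phi\,\mathrm{II}(\tau,\tau)-\phi_n|\tau|^2,
\]
and the last two terms cancel between the two sides. On $\Sph^2$ it equals
\[
-\dv(\phi U_rt)+2\phi\langle t,\nabla U_r\rangle+2U_r\langle t,\nabla\phi\rangle-(\phi+\phi_r)|t|^2-2\phi U_r^2.
\]

Apply the divergence theorem to $X$ times a cutoff that vanishes within distance $\epsilon$ of $\partial\Sigma$. The interior error tends to zero, since $X\in L^2$ and $\partial\Sigma$ has codimension two. Since $U$ is $C^1$ on each closed side, the two tangential divergences contribute $\int_{\partial\Sigma}\phi aU_r$ and $-\int_{\partial\Sigma}\phi aU_r$. These cancel. We have used here that the faces meet orthogonally.

Finally, expand $\langle\Theta(\tau+an),n\rangle$ on $\Sigma$ in powers of $a$. The quadratic term vanishes because $\Theta(n)\perp n$. The linear term is $a\langle Y,\nabla g\rangle$. The constant term is odd in $n$ and cancels between the two sides. So the total flux of $\phi\,\Theta(F)$ through $\Sigma$ is $\int_\Sigma\phi\rho\langle Y,\nabla g\rangle$.
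\end{proof}

Differentiating $\Theta$ gives
\[
\dv\Theta(F)=\langle F,e\rangle\langle B,\nabla^2U\rangle-\nabla^2U(e,BF)+q(F),
\]
where
\[
q(F)=\langle\nabla_{BF}e,F\rangle+\langle F,e\rangle\langle\dv B,F\rangle-\langle(\nabla_eB)F,F\rangle-\langle BF,F\rangle\dv e.
\]
Completing the square, we find for $\phi\geq0$ that
\begin{equation}
\label{Esquare}
\begin{split}
\phi|\nabla^2U|^2-2\dv(\phi\,\Theta(F))\geq{}&-\phi\big(|B|^2\langle F,e\rangle^2+2q(F)\big)\\
&-C_\phi|BF|\big(|\nabla^2U|+|F|\big).
\end{split}
\end{equation}

Suppose that along a surface $M$ we have $e=\nu$, $B\nu=0$, and $B=\zeta\,d\nu$ on $TM$ for some function $\zeta$. For an orthonormal tangent frame $e_1,e_2$, we get $q(\nu)=\sum_i\langle(\nabla_{e_i}B)e_i,\nu\rangle=-\zeta|A|^2$. Hence
\begin{equation}
\label{Egain}
-|B|^2-2q(\nu)=(2\zeta-\zeta^2)|A|^2\quad\text{on }M.
\end{equation}

\section{On the Curvature of Embedded Surfaces}
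\label{Scurv}

\begin{theorem}
\label{Tmu}
Every nonflat surface $M\subset\B^3$ has $\mu(M)>1$.
\end{theorem}

Let $\pm\kappa_0$, with $\kappa_0\geq0$, be the principal curvatures of $M$. For distinct $x,y\in M$, put $z=y-x$ and
\[
\kappa(x,y):=\frac{2\langle z,\nu(x)\rangle}{|z|^2},\qquad v(x):=\frac{2\langle x,\nu(x)\rangle}{1-|x|^2}.
\]
These are the curvatures of two spheres tangent to $M$ at $x$: the one through $y$, and the one orthogonal to $\Sph^2$. The function $v$ extends smoothly to $\partial M$, where $v=A(\eta,\eta)\leq\kappa_0$. Define
\[
\kappa_+(x):=\max\Big\{\sup_{y\neq x}\kappa(x,y),\,v(x)\Big\}.
\]
Define $\kappa_-$ in the same way using $-\nu$, and set $\omega:=\kappa_++\kappa_-$.

Since $M$ is embedded, $\kappa$ extends continuously to the blow-up of the diagonal, where its values are the normal curvatures. So $\kappa_\pm$ are finite and continuous, and $\kappa_\pm\geq\kappa_0$. They are also positive. Indeed, $M$ cannot lie on one side of a tangent plane: at an interior point this follows from the maximum principle, and at a boundary point from $\int_{\partial M}x=0$.

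The endomorphisms $P_\pm:=\kappa_\pm I\mp A$ are nonnegative, and $P_++P_-=\omega I$. A \emph{lower barrier} for a function at $x$ is a smooth function near $x$ that lies below it and agrees with it at $x$.

\begin{lemma}
\label{Lbarrier}
At every $x\in M$, the function $\kappa_+$ has a lower barrier $\kappa_+^*$ with the following properties at $x$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $x$ is interior, there is $\xi_+\in T_xM$ with
\[
\nabla\kappa_+^*=P_+\xi_+,\qquad\Delta\kappa_+^*+|A|^2\kappa_+^*\geq2\langle P_+\xi_+,\xi_+\rangle.
\]
\item If $x\in\partial M$, then $\partial_\eta\kappa_+^*\leq-\langle P_+\eta,\eta\rangle$.
\end{enumerate}
The same holds for $\kappa_-$.
\end{lemma}

\begin{proof}
For fixed $y$, differentiation gives
\begin{equation}
\label{Egrad}
\nabla_x\kappa=(\kappa I-A)\xi,\qquad\xi:=2z^\top/|z|^2.
\end{equation}
At an interior point $x$ there are three cases.

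Case 1: $\kappa_+(x)=\kappa_0(x)$. Let $Ae_1=\kappa_0e_1$. Along the geodesic $\gamma$ in direction $e_1$, we have $\kappa(x,\gamma(s))=\kappa_0+\frac s3e_1(\kappa_0)+O(s^2)$. So $e_1(\kappa_0)=0$. Take $\kappa_+^*=\kappa_0$ and $\xi_+=\nabla\kappa_0/(2\kappa_0)$. Then (i) holds with equality, by Simons' identity $\Delta\log\kappa_0=-|A|^2$.

Case 2: $\kappa_+(x)=v(x)$. Take $\kappa_+^*=v$ and $\xi_+=2x^\top/(1-|x|^2)$. Since $\langle x,\nu\rangle$ is a Jacobi field and $\Delta|x|^2=4$, we get $\nabla v=P_+\xi_+$ and
\[
\Delta v+|A|^2v=2\langle P_+\xi_+,\xi_+\rangle+\frac{4v}{1-|x|^2}.
\]
So (i) holds with strict inequality.

Case 3: $\kappa_+(x)>\max\{\kappa_0(x),v(x)\}$. Then $\kappa_+(x)=\kappa(x,y)$ for some $y\neq x$. The function
\[
y'\mapsto\kappa_+(x)|y'-x|^2-2\langle y'-x,\nu(x)\rangle
\]
is nonnegative on $M$ and vanishes at $y$. If $y$ lay on $\partial M$, its outward derivative there would be $(1-|x|^2)(\kappa_+-v)>0$, which is impossible. So $y$ is an interior critical point. This says that the reflection $\Rcap$ in $z^\perp$ takes $T_xM$ to $T_yM$.

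Let $\hat y=\exp_y\circ\,\Rcap\circ\exp_x^{-1}$ and $\kappa_+^*(x')=\kappa(x',\hat y(x'))$. Regard $z=\hat y(x')-x'$ as a function of $x'$. At $x$ it satisfies $\partial_iz=-\xi_iz$, and $\Delta z=0$ by minimality. Therefore
\begin{gather*}
\nabla|z|^2=-2|z|^2\xi,\qquad\Delta|z|^2=2|z|^2|\xi|^2,\\
\Delta\langle z,\nu\rangle=-|A|^2\langle z,\nu\rangle+|z|^2A(\xi,\xi).
\end{gather*}
The quotient rule gives (i), with equality and with $\xi_+=\xi$.

Now let $x\in\partial M$. If $\kappa_+(x)=\kappa_0(x)$, take $\kappa_+^*=\kappa_0$. The Codazzi equation gives $\partial_\eta\kappa_0=-2\kappa_0\leq-\langle P_+\eta,\eta\rangle$. Otherwise $\kappa_+(x)=\kappa(x,y)$ for some $y\neq x$, and we take $\kappa_+^*=\kappa(\cdot,y)$. Since $|y|\leq1=|x|$, we have $\langle\xi,\eta\rangle\leq-1$. As $\eta$ is principal, (ii) follows from \eqref{Egrad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmu}]
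Suppose $\mu=\mu(M)\leq1$. The minimizer in \eqref{Emu} is a smooth function $f>0$ with $\Delta f=|A|^2f$ and $\partial_\eta f=\mu f$.

Let $\omega^*=\kappa_+^*+\kappa_-^*$. At an interior point of contact, put $\xi_0=\nabla\omega^*/\omega$. Lemma \ref{Lbarrier} gives
\begin{equation}
\label{Eomega}
\Delta\omega^*+|A|^2\omega^*\geq\frac{2|\nabla\omega^*|^2}{\omega^*}+2\sum_\pm\langle P_\pm(\xi_\pm-\xi_0),\xi_\pm-\xi_0\rangle.
\end{equation}
At a boundary point it gives $\partial_\eta\omega^*\leq-\omega^*$. So $\psi=1/(f\omega)$ satisfies, in the sense of upper barriers,
\[
\dv(f^2\nabla\psi)\leq0\ \text{ in }M,\qquad\partial_\eta\psi\geq(1-\mu)\psi\geq0\ \text{ on }\partial M.
\]
The strong maximum principle and the Hopf lemma hold for barrier supersolutions \cite{Calabi}. Hence $\psi$ is constant.

Thus $\omega$ is a multiple of $1/f$. In particular it is smooth, and $\Delta\omega+|A|^2\omega=2|\nabla\omega|^2/\omega$. Compare this with \eqref{Eomega}, using $\omega^*\leq\omega$. At every interior point, and for every choice of barriers, we conclude that:
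\begin{itemize}
\item Case 2 does not occur;
\item $P_\pm(\xi_\pm-\xi_0)=0$, where $\xi_0=-\nabla\log f$;
\item $\omega-\omega^*$ has zero Hessian.
\end{itemize}

Suppose the open set $O$ of interior points with $\kappa_+>\kappa_0$ is nonempty. On $O$ we are in Case 3 and $P_+$ is invertible. So every maximizing point $y$ satisfies
\begin{equation}
\label{Exi}
2z/|z|^2=\xi_0+\kappa_+\nu.
\end{equation}
The maximizer $y=y(x)$ is therefore unique. It follows that $\kappa_+$ is $C^1$ on $O$, with $\nabla\kappa_+=(\kappa_+I-A)\xi_0$. Hence $\kappa_+$ and $y(\cdot)$ are smooth on $O$.

We claim that $dy=\Rcap$. The function $\kappa_+(x')-\kappa(x',y')$ is nonnegative and vanishes on the graph of $y(\cdot)$. So its Hessian at $(x,y(x))$ annihilates $(X,dy(X))$ for each $X\in T_xM$. It also annihilates $(X,\Rcap X)$, because $0\leq\kappa_+-\kappa_+^*\leq\omega-\omega^*$. It therefore annihilates $(0,W)$, where $W=dy(X)-\Rcap X$. By \eqref{Egrad} and $\partial_W\kappa=0$, this gives $P_+\partial_W\xi=0$. Thus $\partial_W(z/|z|^2)=0$, and $W=0$.

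Consequently $\partial_iz=-(\xi_0)_iz$ on $O$. Taking the divergence of \eqref{Exi} along $M$ now gives $\dv\xi_0=|\xi_0|^2$, which says that $\Delta f=0$. Then $A=0$ on $O$, a contradiction.

So $\kappa_+=\kappa_0$ everywhere, and likewise $\kappa_-=\kappa_0$. Applying Case 1 on both sides gives $\nabla\kappa_0=0$. Since $\kappa_0>0$, this contradicts Simons' identity.
\end{proof}

\section{Configurations with Equatorial Disks}

We use an elementary fact about a symmetric form $Q$ of index one. Suppose $Q(h)\leq0$ and $h\notin\ker Q$. Then $Q\geq0$ on the $Q$-orthogonal complement of $h$. On that complement, $Q$ vanishes only on $\ker Q+\R h$, and only on $\ker Q$ if $Q(h)<0$.

Let $D=\B^3\cap\{x_3=0\}$, and let $V$ be a configuration that does not have $D$ as a sheet. Let $\nn$ be the measure $|\nabla x_3|\,ds$ on the curves where the sheets of $V$ meet $D$, counted with multiplicity. Integrating by parts over $\{x_3>0\}$ gives
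\begin{equation}
\label{En}
Q_V(x_3^+,u)=-\int u\,d\nn.
\end{equation}
Taking $u=1$, a linear function, and $x_3^+$ in turn gives
\[
\nn\neq0,\qquad\int x\,d\nn=0,\qquad Q_V(x_3^+)=0.
\]
Taking $u$ to be a cutoff function gives $\nn(B_r)\leq Cr$, so $\nn$ is a bounded functional on $H^1(D)$. Also $\nn(\partial D)=0$, by unique continuation.

\begin{lemma}
\label{Lgreen}
There is $h\in H^1(D)$ with $Q_D(h,u)=-\int u\,d\nn$ for all $u$, and with $Q_D(h)\leq0$. The inequality is strict unless $\spt\nn$ lies in a line.
\end{lemma}

\begin{proof}
For $|p|<1$ and $x\in\B^3$, let $N_s=(1-2s\langle x,p\rangle+s^2|x|^2|p|^2)^{1/2}$ and
\[
G(x,p):=1+\log|x-p|+\log N_1+2\int_0^1\frac{\log N_s+s\langle x,p\rangle}{s^2}\,ds.
\]
Identify a plane through $0$, $x$ and $p$ with $\mathbb C$, and put $w=x\bar p$. Then
\[
G=1+\log|x-p|+\log|1-w|-2\re\sum_{k\geq2}\frac{w^k}{k(k-1)}.
\]
Expanding the logarithms shows that
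\begin{equation}
\label{EGrobin}
\partial_rG-G=2\langle x,p\rangle\quad\text{for all }x\in\Sph^2.
\end{equation}
Since $\int p\,d\nn=0$, the function $h=\frac1{2\pi}\int G(\cdot,p)\,d\nn(p)$ solves $\Delta h=\nn$ on $D$ with $\partial_rh=h$ on $\partial D$. This is the required identity.

On any minimal surface,
\[
\Delta\log|x-a|=\frac{2\langle x-a,\nu\rangle^2}{|x-a|^4}\geq0.
\]
For $p\neq0$, $N_s$ is a multiple of the distance from $x$ to a point outside the ball, and for $p=0$ it is constant. Hence $\Delta G(\cdot,p)\geq2\langle x-p,\nu\rangle^2/|x-p|^4$ on every sheet of $V$.

For $p\in D$, apply Green's formula to $x_3$ and $G(\cdot,p)$ on $V^+=V\cap\{x_3>0\}$. The pole contributes nothing, since $x_3(p)=0$. Then integrate in $p$. The term coming from \eqref{EGrobin} drops out, leaving
\[
-2\pi Q_D(h)=\iint G\,d\nn\,d\nn\geq\int\!\!\int_{V^+}\frac{2x_3\langle x-p,\nu\rangle^2}{|x-p|^4}\,d\|V\|(x)\,d\nn(p).
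\]
If the right side vanishes, then $\spt\nn$ lies in a tangent plane of $V^+$ as well as in $D$, and hence in a line.
\end{proof}

\begin{prop}
\label{Pdisk}
The limit configurations $V$ in Theorem \ref{Tmain} have $\sigma_4(V)>1$.
\end{prop}

\begin{proof}
We add the disks one at a time. Suppose $Q_V$ has index one. The form $Q_D$ has index one, and its kernel consists of the linear functions. By \eqref{En} and Lemma \ref{Lgreen}, both $Q_V(u)$ and $Q_D(u)$ are nonnegative when $\int u\,d\nn=0$. So $Q_{V+D}$ has index one.

Suppose in addition that $\spt\nn$ does not lie in a line, and let $u\in\ker Q_{V+D}$. Pairing with $x_3^+$ gives $\int u\,d\nn=0$, so $Q_V(u)=Q_D(u)=0$. Hence $u|_D$ is linear, and $u|_V-cx_3^+\in\ker Q_V$ for some $c$. Pairing with $1$ gives $c=0$. If $\ker Q_V=\Coord$, then $u$ is given by one linear function on $V$ and another on $D$. They agree on $\spt\nn$, and hence on $D$. So $\ker Q_{V+D}=\Coord$.

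The assumption on $\spt\nn$ is automatic when $V$ is not planar and $\ker Q_V=\Coord$. If it fails, then since $\int x\,d\nn=0$ we may assume $x_1=0$ on $\spt\nn$. The function $u=x_1\mathbf 1_{\{x_3>0\}}$ then lies in $H^1(V)$ and has $Q_V(u)=0=\int u\,d\nn$. So $u=\ell+cx_3^+$ with $\ell$ linear. Every sheet meets both open half-balls, so analyticity gives $\ell=0$ and $x_1=cx_3$ on $V$. This is a contradiction.

For $m\geq1$, the proposition follows by induction from $V=mM$. For $m=0$, order the disks so that $D_1,D_2,D_3$ have no common diameter. Each sum of two of them has index one, and meets the third in two distinct diameters. So their sum has index one, and an element of its kernel is linear on each of the three disks. Being continuous across the three diameters, it lies in $\Coord$. The induction now proceeds as before.
\end{proof}

\section{Main Results}

\subsection*{Results for surfaces in $\B^3$}

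\begin{theorem}
\label{Tlsc}
If surfaces $\Sigma_j$ converge as varifolds to a configuration $V=mM+M_1+\dots+M_l$, then for every $k$,
\[
\liminf_{j\to\infty}\sigma_k(\Sigma_j)\geq\min\Big\{\sigma_k(V),\ \frac{1+\mu(M)}2\Big\}.
\]
When $m=0$ the second entry is omitted.
\end{theorem}

\begin{proof}
Suppose instead that $\sigma_k(\Sigma_j)$ converges to a number $\bar\sigma$ below this minimum. We pass to subsequences freely, and often drop the index $j$.

\smallskip
\emph{Step 1: the drift and the weight.} Fix $\beta$ with $2\bar\sigma-1<\beta<\mu(M)$. Choose a smooth $\zeta:M\to[0,1]$ that vanishes near $M\cap\bigcup M_i$ and equals $1$ outside a set of small area. If that area is small enough, the form
\[
\int_M\left(|\nabla f|^2+(2\zeta-\zeta^2)|A|^2f^2\right)-\beta\int_{\partial M}f^2
\]
is positive definite. Its first Robin eigenfunction $\phi_0>0$ satisfies
\begin{equation}
\label{Ephi}
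-\Delta_M\phi_0+(2\zeta-\zeta^2)|A|^2\phi_0>0\ \text{ on }M,\qquad\partial_r\phi_0>(2\bar\sigma-1)\phi_0
\end{equation}
with the second inequality holding on $\partial M$. Extend $\phi_0$ to a positive function on $\B^3$. We can arrange the second inequality on all of $\Sph^2$ by multiplying by $\exp((|x|^2-1)\gamma)$, where $\gamma\geq0$ vanishes near $M$ and is large elsewhere.

Choose $e$ and $B$ as in \eqref{Egain}, with $B=0$ near $\bigcup M_i$. If $m=0$, simply take $B=0$, $e=0$ and $\phi_0=\exp(\bar\sigma|x|^2)$. The expression \eqref{EY} is a continuous function of the point and the tangent plane, and it vanishes on every sheet of $V$. So the field $Y_j$ on $\Sigma_j$ satisfies $\|Y_j\|_{L^4}\to0$.

\smallskip
\emph{Step 2: perturbed eigenfunctions.} On the complex Hilbert space $H^1(\Sigma_j)$, define operators $T$ and $K$ by
\[
\langle Tu,w\rangle=\int_{\partial\Sigma_j}u\bar w,\qquad\langle Ku,w\rangle=\int_{\Sigma_j}\langle Y_j,\nabla u\rangle\bar w.
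\]
The operator $T$ is compact and self-adjoint, with nonzero eigenvalues $1/(1+\sigma_i(\Sigma_j))$. By Lemma \ref{Lunif}(i), $\|K\|\to0$. So $T'=(I-K)^{-1}T$ satisfies $\|T'-T\|\to0$.

By Lemma \ref{Lunif}(iii), we may assume that $\sigma_0,\dots,\sigma_N$ converge to limits in $[0,\bar\sigma]$, for some $N\geq k$, while $\liminf\sigma_{N+1}>\bar\sigma$. Take a fixed contour that separates the corresponding $N+1$ eigenvalues of $T$ from the rest of its spectrum. The Riesz projections of $T$ and $T'$ for this contour differ by $o(1)$ in norm. So $T'$ has an invariant subspace $\Vcal_j$ of dimension $N+1$, on which it has a uniformly bounded inverse, and
\begin{equation}
\label{Eray}
\int_{\Sigma_j}|\nabla g|^2\leq(\bar\sigma+o(1))\int_{\partial\Sigma_j}|g|^2\qquad\text{for }g\in\Vcal_j.
\end{equation}

Let $S=(T'|_{\Vcal_j})^{-1}-I$. Each $g\in\Vcal_j$ is smooth and solves
\begin{equation}
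\label{Edrift}
\Delta g+\langle Y_j,\nabla g\rangle=0\ \text{ in }\Sigma_j,\qquad\partial_\eta g=Sg\ \text{ on }\partial\Sigma_j.
\end{equation}
Choose an orthonormal basis $g_0,\dots,g_N$ of $\Vcal_j$ in which $S$ is triangular:
\[
Sg_i=s_ig_i+\sum_{a<i}c_{ia}g_a.
\]
The coefficients are bounded. Since $T$ is self-adjoint, each $s_i$ converges to a real number in $[0,\bar\sigma]$.

\smallskip
\emph{Step 3: extension.} By Lemma \ref{Lunif}(iv) and compactness, there is a uniform inequality $\|W\|_{H^1(\B^3)}\leq C\|\nabla W\|_{L^2}$ for functions vanishing on $\Sigma_j$, with $j$ large, or on $\spt V$. Choose a cutoff $\chi:\Sph^2\to[0,1]$ equal to $1$ near $\Sph^2\cap\spt V$. Since $H^1(\B^3)$ embeds in $L^4(\Sph^2)$, we can make the area of its support so small that all such $W$ satisfy
\begin{equation}
\label{Ecoer}
(1+\bar\sigma)\int_{\Sph^2}\chi|W|^2\leq\frac12\int_{\B^3}|\nabla W|^2.
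\end{equation}
The Lax-Milgram theorem then gives, successively, functions $U_0,\dots,U_N$ that are harmonic off $\Sigma_j$ and satisfy
\[
U_i=g_i\ \text{ on }\Sigma_j,\qquad\partial_rU_i=\chi\Big(s_iU_i+\sum_{a<i}c_{ia}U_a\Big)\ \text{ on }\Sph^2.
\]

Along $\partial\Sigma_j$ the two faces are orthogonal, and the two boundary conditions are compatible by \eqref{Edrift}. Subtract a function with the same boundary data, and reflect evenly across $\Sph^2$. This gives a Dirichlet problem with Lipschitz coefficients on a $C^{1,1}$ domain, to which the $W^{2,p}$ theory applies. So the $U_i$ are admissible. No uniformity in $j$ is needed for this.

\smallskip
\emph{Step 4: the extensions are bounded.} Put
\[
E(U)=\|U\|_{H^1(\B^3)}^2+\int_{\Sph^2}|t|^2.
\]
We claim that every $E(U_i)$ is bounded as $j\to\infty$. If not, let $i$ be the first index for which $E(U_i)\to\infty$ along a subsequence. Put $U=U_i/E(U_i)^{1/2}$ and $s=\lim s_i$. Then $E(U)=1$, the trace $g$ of $U$ has $\|g\|\to0$, and
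\[
U_r=\chi(s_iU+W)\ \text{ on }\Sph^2,\qquad E(W)\to0.
\]

A weak limit of $U$ vanishes on $\spt V$ by Lemma \ref{Lunif}(iv). Away from $\spt V$ it is harmonic and satisfies $U_r=s\chi U$. By Hardy's inequality it is an $H^1$ limit of functions vanishing near $\spt V$, so it may be used as a test function. Then \eqref{Ecoer} shows that it is zero. Hence $U\to0$ in $L^2(\B^3)$, and $U,U_r\to0$ in $L^2(\Sph^2)$. By elliptic estimates, $U\to0$ in $H^2_{\mathrm{loc}}(\B^3\setminus\spt V)$.

We may therefore assume that
\[
\re(F\otimes\bar F)\,dx\rightharpoonup\Mcal,\qquad|t|^2\,d\mathcal H^2\llcorner\Sph^2\rightharpoonup\bb.
\]
Here $\Mcal$ is a nonnegative matrix-valued measure. Both measures are supported on $\spt V$, and the masses of $\tr\Mcal$ and $\bb$ sum to $1$.

Apply \eqref{Ereilly} to the real and imaginary parts of $U$, and add. By \eqref{Edrift}, \emph{the integral over $\Sigma_j$ vanishes}. The choice $\phi=1$ gives
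\[
\int|\nabla^2U|^2\leq C+C\int|F||\nabla^2U|,
\]
so $\int|\nabla^2U|^2\leq C$. For a general $\phi$, we obtain in the limit
\[
\Big|\int\langle\nabla^2\phi-(\Delta\phi)I,d\Mcal\rangle\Big|\leq C\|\phi\|_{C^1}.
\]
Take $\phi=\epsilon^2\Psi(y/\epsilon)$, where $y$ is any smooth function, $\Psi\in C_c^\infty(\R)$ and $\Psi''(0)=1$. Letting $\epsilon\to0$, dominated convergence gives
\[
\int_{\{y=0\}}\big\langle|\nabla y|^2I-\nabla y\otimes\nabla y,\,d\Mcal\big\rangle=0.
\]
So the restriction of $\Mcal$ to a sheet, a plane, or $\Sph^2$ is a multiple of the tensor square of the unit normal. In particular, $\Mcal$ gives no mass to the set where two of these meet transversally, nor to any point. It follows that $\Mcal$ gives no mass to $Z$ or to the boundaries of the sheets.

Near an interior point of $M_a\setminus Z$, Allard's theorem \cite{Allard} shows that $\Sigma_j$ is a single graph converging smoothly. There $g$ extends, constant in the normal direction, to a function $\tilde g$ that tends to zero in $H^1$. Testing the equation for $U$ with a cutoff times $U-\tilde g$ shows that $F\to0$ in $L^2$ near the point. We conclude that
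\[
\Mcal=\nu\otimes\nu\ \mm
\]
for a measure $\mm$ on $M$, with $\mm=0$ if $m=0$. In particular, $BF\to0$ in $L^2(\B^3)$.

Now take $\phi=\phi_0$ in \eqref{Ereilly}. Since $M$ is minimal, $\nabla^2\phi_0(\nu,\nu)-\Delta\phi_0=-\Delta_M\phi_0$ on $M$. By \eqref{Esquare} and \eqref{Egain}, the lower limit of the left side is at least
\[
\int\big(-\Delta_M\phi_0+(2\zeta-\zeta^2)|A|^2\phi_0\big)\,d\mm.
\]

On the right side, the last integral tends to zero. Indeed $U_r\to0$. Moreover $\langle\Theta(t),x\rangle=0$ for every $t\perp x$ at points of $\spt\bb$: on $\partial M$ we have $e\perp x$ and $Bx\parallel x$, and on $\partial M_a$ we have $B=0$. Since $\chi=1$ near $\spt\bb$, the right side converges to
\[
\int\big((2s-1)\phi_0-\partial_r\phi_0\big)\,d\bb.
\]
As $s\leq\bar\sigma$, the inequalities \eqref{Ephi} force $\mm=0$ and $\bb=0$. This contradicts the normalization and proves the claim.

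\smallskip
\emph{Step 5: conclusion.} By Step 4, each $U_i$ converges weakly in $H^1(\B^3)$. By Lemma \ref{Llimit}, its limit restricts to some $u_i\in H^1(V)$. By \eqref{Eray} and Lemma \ref{Lunif}(ii), (iv), the functions $u_0,\dots,u_N$ are linearly independent. By \eqref{Eray} and Lemma \ref{Llimit}, every $u$ in their span satisfies $\int_V|\nabla u|^2\leq\bar\sigma\int_{\partial V}|u|^2$. Hence $\sigma_k(V)\leq\sigma_N(V)\leq\bar\sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
Theorem \ref{Tlsc}, Theorem \ref{Tmu} and Proposition \ref{Pdisk} give $\sigma_4(\Sigma_j)>1$ for large $j$. For large $j$ the surface $\Sigma_j$ is not planar, so the constants and $\Coord(\Sigma_j)$ account for all four eigenvalues $\sigma_0,\dots,\sigma_3$.
\end{proof}

\subsection*{Results for surfaces in $\Sph^3$}

For a closed embedded minimal surface $M\subset\Sph^3$, let $\mu(M)$ denote the lowest eigenvalue of $-\Delta+|A|^2$.

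\begin{prop}
\label{Psphere}
Let $M$ and $\Sigma_j$ be closed embedded minimal surfaces in $\Sph^3$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $M$ has genus at least two, then $\mu(M)>2$.
\item If $\Sigma_j\to mM$ as varifolds, then $\liminf\lambda_k(\Sigma_j)\geq\min\{\lambda_k(M),1+\frac12\mu(M)\}$ for every $k$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Follow Section \ref{Scurv} with $z=y-x\in\R^4$. There is no boundary, and $v$ is omitted. Simons' identity now reads $\Delta\log\kappa_0=2-|A|^2$. In Case 3 we have $\Delta z=-2z$, which adds $-4|z|^2$ to $\Delta|z|^2$ and $-2\langle z,\nu\rangle$ to $\Delta\langle z,\nu\rangle$. So Lemma \ref{Lbarrier}(i) and \eqref{Eomega} hold with $|A|^2-2$ in place of $|A|^2$.

Suppose $\mu\leq2$, and let $f>0$ solve $\Delta f=(|A|^2-\mu)f$. Then $\psi=1/(f\omega)$ satisfies $\dv(f^2\nabla\psi)\leq(\mu-2)f^2\psi$. So $\psi$ is constant and $\mu=2$.

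On $O$, equation \eqref{Exi} becomes $2z/|z|^2=\xi_0+\kappa_+\nu-x$, and $dy=\Rcap$ as before. Taking the divergence gives $\dv\xi_0=|\xi_0|^2+2$. Thus $\Delta f=-2f$, and again $A=0$ on $O$. So $O$ is empty. As before, $\kappa_0$ is a positive constant. Simons' identity then gives $|A|^2=2$, so $M$ is intrinsically flat and has genus one.

(ii) Lemmas \ref{Lunif} and \ref{Llimit} hold with the usual $H^1$ norm, and with $\int_{\Sigma_j}|u|^2$ in place of the boundary integral. Suppose $\lambda_k(\Sigma_j)\to\bar\lambda$, with $\bar\lambda$ below the minimum. Take $\zeta=1$, and let $\phi_0$ be a positive extension of the first eigenfunction of $-\Delta_M+|A|^2$.

Define $T$ by $\langle Tu,w\rangle=\int_{\Sigma_j}u\bar w$. Step 2 then gives functions with $-\Delta g-\langle Y_j,\nabla g\rangle=Sg$. Let $U_i$ be the harmonic extension of $g_i$ to both sides, and let $E(U)=\|U\|^2_{H^1(\Sph^3)}$.

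In \eqref{Ereilly}, the Ricci curvature adds $2\phi|F|^2$ to the left integrand, and the integrals over $\Sph^2$ are absent. For the normalized function $U$ of Step 4, Green's formula turns the right side into
\[
2\re\int_{\Sph^3}\big\langle\nabla\bar U,\nabla\big(\phi(s_iU+W)\big)\big\rangle.
\]
This is bounded by $C\|\phi\|_{C^1}$, and it converges to $2s\int\phi\,d\tr\Mcal$. The rest of Step 4 gives $\Mcal=\nu\otimes\nu\,\mm$, with $\mm$ of mass one, and
\[
(\mu(M)+2)\int\phi_0\,d\mm\leq2s\int\phi_0\,d\mm.
\]
This contradicts $s\leq\bar\lambda$. So the extensions are bounded, and Step 5 gives the contradiction $\lambda_k(M)\leq\bar\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsphere}]
By hypothesis $\lambda_5(M)>2$. Proposition \ref{Psphere} gives $\lambda_5(\Sigma_j)>2$ for large $j$. The constants and the four coordinate functions account for $\lambda_0,\dots,\lambda_4$.
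\end{proof}

\section{Applications}
\label{Sapp}

\subsection*{Surfaces near a given surface}

\begin{corollary}
Let $M$ be as in Theorem \ref{Tmain} or Theorem \ref{Tsphere}, and let $\Lambda>0$. There is $\delta>0$ such that Conjecture \ref{CFL}, respectively Conjecture \ref{CYau}, holds for every surface of area at most $\Lambda$ contained in the $\delta$-neighborhood of $M$.
\end{corollary}

\begin{proof}
Take counterexamples with $\delta\to0$. By monotonicity, Allard's compactness theorem and the constancy theorem, a subsequence converges to $mM$ for some integer $m\geq1$. This contradicts the theorem.
\end{proof}

\subsection*{Doublings and desingularizations of the critical catenoid}

The critical catenoid $\mathbb K$ has $\firsteigen=\Coord$ \cite{FraserSchoen}. As their genus grows, the doublings of Kapouleas-McGrath \cite{LDG} converge to $2\mathbb K$. The desingularizations of Kapouleas-Li \cite{KapLi} converge to $\mathbb K+D$. So Conjecture \ref{CFL} holds for all members of both families with large genus. It also holds eventually along any other sequence with one of these limits, symmetric or not.

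\subsection*{Other initial surfaces}

In genus zero, $\sigma_1=1$ by \cite{CG}, and $\sigma_1$ has multiplicity at most three \cite{FraserSchoen}. So every nonflat surface of genus zero may serve as $M$ in Theorem \ref{Tmain}. So may any nonflat surface covered by \cite[Theorem 5.2]{KM}. Since the conclusion of the theorem is the same as its hypothesis, it can also be iterated. In $\Sph^3$, Theorem \ref{Tsphere} applies to the Lawson surfaces of genus at least two and to the Karcher-Pinkall-Sterling surfaces; see \cite{ChoeSoret} and \cite[Section 1]{KM}.

\subsection*{Limits not covered}

\begin{remark}[Surfaces in $\B^3$]
For a disk, $\mu(D)=0$, and Theorem \ref{Tlsc} gives only the bound $\frac12$. A hidden mode really occurs for stackings of the disk, namely the height function. For two or more disks through a common diameter, $\sigma_4(V)=1$, so semicontinuity cannot decide the conjecture. Symmetric examples of both kinds are treated in \cite{KM}. When two nonflat sheets cross, Theorem \ref{Tlsc} applies, but we do not know whether $\sigma_4(V)>1$.
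\end{remark}

\begin{remark}[Surfaces in $\Sph^3$]
The Clifford torus has $\mu=2$, which is the borderline value. For any sequence converging to a multiple of it, Proposition \ref{Psphere} gives $\lambda_1(\Sigma_j)\to2$, but not equality for large $j$. For Wiygul's symmetric stackings, equality is proved in \cite{Pigazzini}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{Andrews} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

\bibitem{ALM} B. Andrews, M. Langford, and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

\bibitem{BrendleArea} S. Brendle, \emph{A sharp bound for the area of minimal surfaces in the unit ball}, Geom. Funct. Anal. 22 (2012).

\bibitem{BrendleLawson} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. 211 (2013).

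\bibitem{BrendleRadius} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015).

\bibitem{Calabi} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. 25 (1958).

\bibitem{Chen} R. Chen, \emph{Yau's first eigenvalue conjecture for embedded minimal hypersurfaces with constant scalar curvature}, arXiv:2611.26893.

\bibitem{CG} O. Chodosh and M. Gianocca, work on first Steklov eigenfunctions of genus zero free boundary minimal surfaces (2026), as reported in \cite[Section 1]{PZ}.

\bibitem{ChoeSoret} J. Choe and M. Soret, \emph{First eigenvalue of symmetric minimal surfaces in $\Sph^3$}, Indiana Univ. Math. J. 58 (2009).

\bibitem{ChoiWang} H.~I. Choi and A.~N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. 18 (1983).

\bibitem{Davies} E.~B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.

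\bibitem{FraserLi} A. Fraser and M. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. 96 (2014).

\bibitem{FraserSchoen} A. Fraser and R. Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. 203 (2016).

\bibitem{GJ} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa 13 (1986).

\bibitem{KapLi} N. Kapouleas and M. Li, \emph{Free boundary minimal surfaces in the unit three-ball via desingularization of the critical catenoid and the equatorial disc}, J. Reine Angew. Math. 776 (2021).

\bibitem{LDG} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, Camb. J. Math. 11 (2023).

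\bibitem{KM} R. Kusner and P. McGrath, \emph{On Steklov eigenspaces for free boundary minimal surfaces in the unit ball}, arXiv:2011.06884.

\bibitem{MS} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem{PZ} D. Parise and J.~J. Zhu, \emph{Uniqueness of free boundary minimal annuli}, arXiv:2609.17512.

\bibitem{Pigazzini} A. Pigazzini, \emph{Yau's conjecture for the stacked Clifford tori of Wiygul}, arXiv:2609.07423.

\bibitem{QiuXia} G. Qiu and C. Xia, \emph{A generalization of Reilly's formula and its applications to a new Heintze-Karcher type inequality}, Int. Math. Res. Not. (2015).

\bibitem{Reilly} R.~C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977).

\bibitem{Yau} S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. 102 (1982).

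\bibitem{Zhao} Y. Zhao, \emph{A spinorial proof of the Lawson conjecture}, arXiv:2612.02841.

\end{thebibliography}

\end{document}
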